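\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Hd}{\mathcal H_{(\mathbf d)}}
\newcommand{\e}{\varepsilon}
\newcommand{\eu}{\mathrm e}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\alg}[1]{\textsf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Real}{Re}

\title{\bf Fast Computation of Zeros of Polynomial Systems of Arbitrary Degree with Logarithmic Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

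\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract.} We give a deterministic finite-precision algorithm for Smale's 17th problem, with no restriction on the degrees. On a random system of $n$ equations with $N$ coefficients it performs, on the average, $\Oh(\sqrt n\,N\log^9N)$ operations on floating-point numbers of $\Oh(\log N)$ bits. The operation count improves on the best bounds known for randomized algorithms in exact arithmetic. For a fixed round-off unit $u$, the probability of failure is bounded by a power of $u$.
\end{quote}

\section{Introduction}

Smale's 17th problem~\cite{Smale} asks whether one zero of $n$ complex polynomial equations in $n$ unknowns can be approximated in average polynomial time. The data space $\Hd$ consists of the systems $f=(f_1,\dots,f_n)$ with $f_i$ homogeneous of degree $d_i\ge2$ in $n+1$ variables. We put $N=\dim_\C\Hd$ and $D=\max_id_i$. Averages refer to the standard Gaussian distribution in the Bombieri--Weyl basis.

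In exact arithmetic the answer is positive. Building on the work of Shub and Smale~\cite{SS1,SS4}, Beltr\'an and Pardo~\cite{BP09,BP11} found a randomized algorithm of average cost $\Oh(nD^{3/2}N^2)$. B\"urgisser and Cucker~\cite{BC11} found a deterministic one of average cost $N^{\Oh(\log\log N)}$, and Lairez~\cite{La17} derandomized the algorithm of Beltr\'an and Pardo at no extra cost. The best bounds we know of are both for randomized algorithms. They are
\begin{equation}\label{eq:records}
 \Oh(nD^{3/2}N^{3/2})\qquad\text{and}\qquad\Oh(n^6D^4N),
\end{equation}
due to Armentano et al.~\cite{ABBCS} and to Lairez~\cite{La20}, respectively. The second is $N^{1+o(1)}$ when both $n$ and $D$ tend to infinity. Related work treats structured systems~\cite{BCL,JLR} and step counts in other norms~\cite{CET}.

Less is known when numbers are rounded. Beltr\'an and Leykin~\cite{BL} bounded the bit cost of following a given path in rational arithmetic. An average-case analysis under finite precision was carried out by Briquel, Cucker, Pe\~na and Roshchina~\cite{BCPR}. Put $\Gamma=D^3N(n+1)^{D+1}$. With a fixed round-off unit $u$, their algorithm fails with probability $\Oh(\Gamma/|\log u|)$. With variable precision, it performs $\Oh(\Gamma N)$ operations on numbers of $\Oh(\Gamma)$ bits, on the average. These bounds are polynomial in $N$ when $D$ is bounded. We improve both results, for all degrees.
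\medskip

\noindent{\bf Theorem A.}\quad{\em There are an absolute constant $c>0$ and a deterministic fixed-precision algorithm \alg{BHFix} with the following property. Let $u\le N^{-1/c}$. Given the rounding of $f\in\Hd$ with round-off unit $u$, the algorithm returns either an approximate zero of $f$ or a failure message. For Gaussian $f$ the probability of failure is at most $u^c$, and the average number of operations is $\Oh(\sqrt n\,N\,|\log u|^9)$.}
\medskip

Failure can be avoided if the algorithm may refine its round-off unit and read the input again. We denote by $u_*(f)$ the finest unit used on input $f$.
\medskip

\noindent{\bf Theorem B.}\quad{\em There is a deterministic variable-precision algorithm \alg{BHVar} which stops for almost every $f\in\Hd$ and, whenever it stops, returns an approximate zero of $f$. For Gaussian $f$, its number of operations and its precision satisfy
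$$
 \E\,\mathsf{cost}(f)=\Oh(\sqrt n\,N\log^9N),\qquad \E\,|\log u_*(f)|=\Oh(\log N).
$$
Its average bit cost is $\sqrt n\,N(\log N)^{\Oh(1)}$.}
\medskip

Three remarks will help to place these results.

{\bf (1)} Since $\log^9N=\Oh(\min\{n,D\}^6\max\{n,D\}^3)$, the operation count in Theorem~B is, up to a constant factor, below both bounds in~\eqref{eq:records} for every degree pattern. Up to logarithmic factors it is at most $N^{7/6}$, and at most $N^{1+1/(2D)}$. For quadratic systems the exponent of $n$ drops from $5.5$ to $3.5$. For fixed $n$, the bound $N^{1+4/n}$ becomes $N\log^9N$.

{\bf (2)} The bound one would most like is $N(\log N)^{\Oh(1)}$ for all degree patterns. Theorem~B attains it when $n\le(\log N)^{\Oh(1)}$. Otherwise it falls short by the factor $\sqrt n$, which we have not been able to remove. We claim no lower bounds, and we have not optimized constants or powers of logarithms.

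{\bf (3)} The algorithms introduce the equations in blocks. They carry a uniformly distributed point along the partial solution varieties, by a flow that preserves volume. Step lengths are controlled in norms built from all the singular values of the Jacobian. Rounding errors tangent to a variety are not corrected. They are hidden under a slightly larger random perturbation, so that the distribution of the point stays under control.

Several ingredients are borrowed. The use of a random system with a uniformly distributed zero comes from Beltr\'an and Pardo~\cite{BP11}. Taking random bits from the low-order digits of the input is Lairez's idea~\cite{La17}. Adding equations gradually is familiar in numerical algebraic geometry~\cite{SVW}, and Newton's method for underdetermined systems is studied in~\cite{SS4}. The invariance of volume is a classical fact, akin to Moser's argument~\cite{Moser}. Picard iteration on interpolation nodes has been used in sampling algorithms~\cite{LSV}.

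\section{Preliminaries}

\subsection{Setting and Notation}

We order the equations so that $2\le d_1\le\dots\le d_n=D$. Logarithms are in base~2. We will use the elementary bounds
\begin{equation}\label{eq:N}
 n^3\le2N,\qquad nD<N,\qquad\min\{n,D\}\le\log N .
\end{equation}
We write $|\cdot|$ for the Euclidean norm and $\bS$ for the unit sphere of $\C^{n+1}$. For a matrix, $\|\cdot\|$ is the spectral norm. For a system it is the Bombieri--Weyl norm, for which the monomials $\binom\ell\alpha^{1/2}X^\alpha$ of degree $\ell$ are orthonormal. If $Z$ has $p$ rows and at least $p$ columns, $\sigma(Z)$ is the least of its $p$ singular values and $Z^\dagger$ is its pseudo-inverse.

A standard complex Gaussian has density $\pi^{-1}\eu^{-|w|^2}$. A {\em standard polynomial} of degree $\ell\ge1$ is $\ell^{-1/2}\sum_\alpha\omega_\alpha\binom\ell\alpha^{1/2}X^\alpha$, with independent standard complex Gaussians $\omega_\alpha$. A {\em standard system} has independent standard entries. Scaling an equation changes neither the zeros nor Newton's operator, so we may regard the input as a standard system.

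Let $G$ be standard of degree $\ell$ and $x\in\bS$. By unitary invariance,
\begin{equation}\label{eq:jet}
 G(x+z)=\ell^{-1/2}a_0+az+G^{\ge2}(z),\qquad z\in x^\perp\simeq\C^n,
\end{equation}
with three independent terms. Here $a_0$ and the entries of the row $a$ are independent standard Gaussians, and $G^{\ge2}$ is a centered Gaussian process with covariance $\ell^{-1}\sum_{j\ge2}\binom\ell j\langle z,z'\rangle^j$.

For a system $h$ of $p\le n$ equations, let $V(h)\subset\PP^n$ and $M(h)\subset\bS$ be its zero sets. For $x\in\bS$ put
$$
 J=J(h,x)=Dh(x)|_{x^\perp},\qquad k=n+1-p,\qquad
 \theta=\theta(h,x)=\min\{1,\sigma(J)\sqrt n/k\}.
$$
We identify a point of $\PP^n$ with a unit representative when the choice does not matter.

\subsection{Approximate Zeros and Finite Precision}\label{ss:model}

A point $x_0\in\PP^n$ is an {\em approximate zero} of $f\in\Hd$ if there is a zero $\zeta$ such that the projective Newton iterates $x_{i+1}=x_i-J(f,x_i)^{-1}f(x_i)$ satisfy $d_\PP(x_i,\zeta)\le2^{1-2^i}d_\PP(x_0,\zeta)$ for all $i$. We need only the following consequence of the Shub--Smale theory~\cite{SS1} (see~\cite[\S1.1]{La17}).

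\begin{theorem}\label{thm:gamma}
Let $\zeta\in\bS$ be a simple zero of $f$ and let $\mu=\|f\|\,\|J(f,\zeta)^{-1}\mathrm{diag}(\sqrt{d_i})\|$. If $d_\PP(x,\zeta)\le1/(3D^{3/2}\mu)$, then $x$ is an approximate zero of $f$.\qed
\end{theorem}

We compute with binary floating-point numbers, whose digits can be read. As in~\cite{BCPR}, arithmetic operations, square roots and elementary functions have relative error at most $u$ and count as one operation each. The input is available only through approximations of its coefficients with relative error at most $u$.

Numbers of modulus below $2^{-1/u}$ are replaced by zero, which affects none of our absolute error bounds. Numbers above $2^{1/u}$, and undefined operations, cause a run to fail. Exponents then have $\Oh(|\log u|)$ bits, and each operation we perform has bit cost $|\log u|^{\Oh(1)}$ on a random access machine.

\subsection{Random Systems with a Random Zero}

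Fix the degrees of $p\le n$ equations. We write $(h,x)\sim\Pi$ if $h$ is standard and, given $h$, the point $x$ is uniformly distributed on $M(h)$. For $p=0$ this means that $x$ is uniform on $\bS$.

\begin{proposition}\label{prop:Pi}
\begin{enumerate}
\item[(i)] Under $\Pi$, the point $x$ is uniform on $\bS$. Given $x$, the matrix $J$ has density proportional to $\det(JJ^*)\eu^{-\|J\|_F^2}$. The terms $h_i^{\ge2}$ are independent of $J$ and of each other, and are distributed as in~\eqref{eq:jet}.
\item[(ii)] If $(h,x)\sim\Pi$ and $h'$ is obtained by deleting the last equation, then $(h',x)\sim\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Almost surely $V(h)$ is a smooth complete intersection, so its volume depends only on the degrees~\cite[Ch.~5]{Mumford}. The normal Jacobian of $h|_\bS$ at a zero is $\det(JJ^*)$. The coarea formula (compare~\cite[Ch.~17]{BC13}) gives
$$
 \E\int_{M(h)}\varphi(h,x)\,dx=\mathrm{const}\int_\bS\E\big[\varphi(h,x)\det(JJ^*)\mid h(x)=0\big]\,dx ,
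$$
and (i) follows from~\eqref{eq:jet}. Appending a row $a$ to a matrix $J'$ multiplies $\det(J'J'^*)$ by $|b|^2$, where $b$ is the component of $a$ orthogonal to the rows of $J'$. For Gaussian $a$ the mean of $|b|^2$ does not depend on $J'$. This gives (ii).
\end{proof}

\begin{lemma}\label{lem:sv}
\begin{enumerate}
\item[(i)] If $Z$ is a standard Gaussian $p\times\nu$ matrix and $\kappa=\nu-p+1\ge1$, then $\Prob\{\sigma(Z)\le s\}\le(\eu\sqrt\nu\,s/\kappa)^{2\kappa}$.
\item[(ii)] Under $\Pi$, the singular values $s_1\le\dots\le s_p$ of $J$ are distributed as those of a standard Gaussian $p\times(n+1)$ matrix. For $t>0$,
$$
 \Prob\{s_j\le t(k+j)/\sqrt{n+1}\}\le(\eu t)^{2(k+j)},\qquad\Prob\{\theta<t\}\le(\eu t)^4 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We follow~\cite{CD}. The eigenvalues of $ZZ^*$ have joint density $Y_{p,\kappa}^{-1}\prod_i\lambda_i^{\kappa-1}\eu^{-\lambda_i}\prod_{i<j}(\lambda_i-\lambda_j)^2$, where $Y_{p,\kappa}=\prod_{j=1}^pj!\,(j+\kappa-2)!$. Bounding $(\lambda_i-\lambda)^2$ by $\lambda_i^2$, we see that the density of the least one is at most
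$$
 \frac{p\,Y_{p-1,\kappa+2}}{Y_{p,\kappa}}\lambda^{\kappa-1}=\frac{\nu!}{(p-1)!\,(\kappa-1)!\,\kappa!}\lambda^{\kappa-1}.
$$
Integrate over $[0,s^2]$, and use $\nu!/(p-1)!\le\nu^\kappa$ and $\kappa!\ge(\kappa/\eu)^\kappa$.

(ii) The weight $\det(JJ^*)$ raises $\kappa$ by one in the joint density. By interlacing, $s_j$ is at least the least singular value of the first $p-j+1$ rows of the $p\times(n+1)$ matrix, to which we apply (i). The last bound follows from the case $j=1$, since $k/\sqrt n\le(k+1)/\sqrt{n+1}$.
\end{proof}

The next procedure, \alg{Insert}, adds equations to a pair $(h,x)$ with $h(x)=0$. It takes polynomials $G_i$ of degrees $\ell_i$, with at most $n$ equations in total. Let $Z$ be the matrix formed by the rows of $J(h,x)$ followed by the rows $DG_i(x)|_{x^\perp}$. Let $b_i$ be the component of the row of $G_i$ orthogonal to all earlier rows of $Z$, viewed as a linear form vanishing at $x$. The procedure returns the polynomials
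\begin{equation}\label{eq:insert}
 g_i=G_i-G_i(x)\langle\cdot,x\rangle^{\ell_i}+(\lambda_i-1)\langle\cdot,x\rangle^{\ell_i-1}b_i,\qquad
 \lambda_i=\sqrt{1+\ell_i|G_i(x)|^2/|b_i|^2}.
\end{equation}

\begin{lemma}\label{lem:insert}
If $(h,x)\sim\Pi$ and $G$ is an independent standard system, then $((h,g),x)\sim\Pi$. Moreover, $\Prob\{\sigma(Z)\le s\}\le\eu(n+1)s$.
\end{lemma}

\begin{proof}
In terms of~\eqref{eq:jet}, formula~\eqref{eq:insert} sets $a_0$ to zero, replaces $b_i$ by $\lambda_ib_i$, and changes nothing else. In particular the span of the first rows is unchanged, and we may add one equation at a time. Given the earlier rows, $b_i$ is a standard Gaussian vector in a space of some dimension $j\ge1$. Thus $|\lambda_ib_i|^2=|b_i|^2+|a_0|^2$ has the Gamma law with parameter $j+1$, and the direction of $b_i$ is uniform and independent of it. This is the Gaussian law weighted by $|b_i|^2$, as Proposition~\ref{prop:Pi}(i) requires.

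Relative to a standard Gaussian matrix, $Z$ has density $\det(JJ^*)/\E\det(JJ^*)$. The determinant is a product of independent Gamma variables with distinct parameters in $\{1,\dots,n\}$. Hence this density has second moment at most $\prod_{j\le n}(j+1)/j=n+1$. Now use the Cauchy--Schwarz inequality and Lemma~\ref{lem:sv}(i).
\end{proof}

\subsection{A Homotopy by Blocks}\label{ss:blocks}

Let $L\ge2\log N+1$ be an integer. Cut $\{1,\dots,n\}$ into the maximal intervals on which both $\lfloor\log d_i\rfloor$ and $\lfloor\log(n+1-i)\rfloor$ are constant. There are at most $L$ of these {\em blocks}. For a block $I=\{p_0+1,\dots,p_1\}$ put $m=p_1-p_0$ and $d=d_{p_1}$. Then $m\le n+1-p_1$, and $d/2\le d_i\le d$ for $i\in I$.

The block is {\em wide} if $n+1-p_1\ge L^4$, and then we put $p=p_1$. Otherwise it is {\em narrow} and we put $p=n$. In both cases $k=n+1-p$ satisfies
\begin{equation}\label{eq:m}
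 m\le kL^4 .
\end{equation}

Suppose that $x$ is a zero of $f_{\le p_0}=(f_1,\dots,f_{p_0})$. We insert equations $g_i$ for $p_0<i\le p$, of degree $d_i$ when $i\in I$ and of degree~1 when $i>p_1$. We then consider the $p$ equations
\begin{equation}\label{eq:ht}
 h_t=\big(f_{\le p_0},\ \cos t\;g_I+\sin t\;f_I,\ g_{>p_1}\big),\qquad0\le t\le\pi/2 .
\end{equation}
The {\em normal flow} $\Phi_{s,t}:V(h_s)\to V(h_t)$ moves a point so that it stays on $V(h_t)$, with velocity orthogonal to $V(h_t)$ in the Fubini--Study metric. For a narrow block this is the usual continuation of an isolated zero.

Let $\Pi_t$ be the law of $(f,g,x)$ when $f$ and $g$ are independent standard systems and $x$ is uniform on $V(h_t)$. Under $\Pi_t$ we have $(h_t,x)\sim\Pi$. The derivative $\dot h_t$ vanishes outside $I$, and its entries in $I$ form a standard system independent of $(h_t,x)$.

\begin{proposition}\label{prop:flow}
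For almost all $(f,g)$, the maps $\Phi_{s,t}$ are volume-preserving diffeomorphisms for all $s,t\in[0,\pi/2]$. In particular, they carry $\Pi_s$ to $\Pi_t$.
\end{proposition}

\begin{proof}
The systems having a zero with $\operatorname{rank}J<p$ lie in a proper algebraic subset. Almost surely $h_0$ and $h_{\pi/2}$ lie outside it, and then the pencil with middle entries $g_I+\lambda f_I$ meets it for finitely many $\lambda\in\C\setminus\{0\}$. Multiplying $f_I$ by a phase rotates these values and preserves the law of $f$. So almost surely none of them is real, and the flow is defined throughout. Under a normal velocity field $\nu$, the volume element changes at the rate $-\langle\mathbf H,\nu\rangle$, where $\mathbf H$ is the mean curvature vector. Complex submanifolds of $\PP^n$ have $\mathbf H=0$ (see~\cite[Ch.~I]{Lawson} for both facts).
\end{proof}

The idealized algorithm starts at a uniform point of $\PP^n$. For each block it inserts $g$, follows the flow up to $t=\pi/2$, and discards the linear equations. By Lemma~\ref{lem:insert} and Propositions~\ref{prop:flow} and~\ref{prop:Pi}(ii), the point is then uniform on $V(f_{\le p_1})$.

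\subsection{Roadmap}

Section~\ref{sec:err} shows how to follow the flow over a time of about $\theta^2/\sqrt n$, and how to absorb the resulting errors. Section~\ref{sec:hom} assembles these steps into a randomized finite-precision algorithm \alg{BH} (Block Homotopy), analyzed in Theorem~\ref{thm:main}. Section~\ref{sec:B} removes the randomness and proves Theorem~B. Theorem~A follows in Section~\ref{sec:A}.

\section{Error Bounds}\label{sec:err}

From now on
$$
 Q=2^L,\qquad\e=Q^{-\gamma},\qquad u\le\e^2,\qquad L\ge C_0\log N .
$$
The letter $C$ denotes absolute constants, possibly different at each occurrence, {\em none of which depends on $\gamma$}. The constants $c_1,C_1,C_2$ below are fixed and are also independent of $\gamma$. We choose the integer $\gamma$ large with respect to all of these, and then $C_0$ large with respect to $\gamma$. The $\Oh$ notation may hide a dependence on $\gamma$. The symbol $\delta\in[\e^2,\e]$ denotes a bound for the errors in the data of a computation.

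\subsection{Basic facts}

The first two facts follow from standard error analysis~\cite{Higham}.

{\bf (F1)} Let $h$ have at most $\Oh(N)$ coefficients, largest degree $d\le D$ and norm at most $Q^C$. Where $|y|^d\le4$, the derivatives of $h$ of order at most three are bounded by $Q^C$. There, $h(y)$ and $Dh(y)$ can be computed with $\Oh(NL)$ operations and error $Q^C\delta$. Indeed, each monomial is a product of at most $\min\{n+1,D\}$ tabulated powers, and it is obtained, with its partial derivatives, to relative error $\Oh(Du)$.

{\bf (F2)} Let $Z$ have at most $n+1$ columns, with $\|Z\|\le Q^C$ and $\sigma(Z)\ge Q^{-C}$. Householder's factorization gives $Z^\dagger$, and the Gram--Schmidt components of the rows of $Z$, with $\Oh(n^3)=\Oh(N)$ operations and error $Q^C\delta$. It is backward stable, and these quantities are $Q^C$-Lipschitz in $Z$. Squaring $(ZZ^*)^{-1}$ a further $\Oh(L)$ times gives $\sigma(Z)$ to within ten percent. By (F1) and (F2), \alg{Insert} costs $\Oh(NL)$ operations and has error $Q^C\delta$ if its inputs have norm at most $Q$ and $\sigma(Z)\ge Q^{-2}$.

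{\bf (F3)} If $U,U'$ are independent and uniform on $[0,1]$, then $\sqrt{-\ln U}\,\eu^{2\pi iU'}$ is a standard complex Gaussian. When $Q^{-3}\le U\le1-Q^{-3}$, its modulus lies in $[Q^{-2},\sqrt{3L}]$, and it is computed with error $Q^C\e^2$ from the first $2\gamma L$ bits of $U$ and $U'$.

\subsection{Two norms attached to a zero}

Let $x\in M(h)$ with $J=J(h,x)$ of rank $p$. Put
$$
 \eta=\theta k/\sqrt n\le\sigma(J),\qquad\Sigma=(JJ^*)^{1/2},\qquad|J|=(J^*J)^{1/2}.
$$
On $x^\perp$ and on $\C^p$, respectively, define
$$
 \|z\|_+^2=|z|^2+\eta^{-1}\langle|J|z,z\rangle,\qquad\|y\|_-^2=\eta^{-1}\langle\Sigma^{-1}y,y\rangle .
$$
These norms serve only in the analysis. The singular value decomposition gives
\begin{equation}\label{eq:norms}
 \|Jz\|_-\le\|z\|_+,\qquad\|J^\dagger y\|_+\le\sqrt2\,\|y\|_-,\qquad
 \eta\|y\|_-\le|y|\le\sqrt{\eta\|J\|}\,\|y\|_- .
\end{equation}
Also $|z|\le\|z\|_+$, with equality on $\ker J$.

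\begin{definition}\label{def:reg}
Let $h=h_t$ and $\dot h=\dot h_t$ be as in~\eqref{eq:ht}, and let $x\in M(h)$. Put
$$
 r=\frac{c_1\eta}{\sqrt{dkL}},\qquad W=\frac{C_1L^4\sqrt n}{\theta^2}\,r .
$$
The triple $(h,\dot h,x)$ is {\em regular} if the following hold.
\begin{enumerate}
\item[(a)] $\|h\|,\|\dot h\|\le Q^2$, $\ \|J\|\le C_1\sqrt{nL}$ and $\theta\ge1/Q$. If the block is wide, $\theta\ge\eu^{-2}$.
\item[(b)] $\|h(x+z)-Jz\|_-\le r/100$ whenever $\|z\|_+\le r$.
\item[(c)] $\|\dot h(x+z)\|_-\le W$ whenever $\|z\|_+\le r$.
\end{enumerate}
\end{definition}

We take $c_1\le1/10$ and $C_1\ge1$. Since $\eta^2\le k^2/n\le k$, we have $dr^2\le1/100$. Clearly $r\le W$.

\begin{proposition}\label{prop:reg}
For suitable $c_1$ and $C_1$, under $\Pi_t$ the triple $(h_t,\dot h_t,x)$ is regular with probability at least $1-CQ^{-4}$.
\end{proposition}

The proof rests on an estimate of Chevet--Gordon type.

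\begin{lemma}\label{lem:sup}
Fix $J$ with $\eta\tr\Sigma^{-1}\le CkL$. Let $Y_1,\dots,Y_p$ be independent continuous centered complex Gaussian processes on $\{\|z\|_+\le r\}$, with $Y_i(0)=0$ and $\E|Y_i(z)-Y_i(z')|^2\le\Lambda^2|z-z'|^2$. Then, with probability at least $1-Q^{-4}$,
$$
 \sup_{\|z\|_+\le r}\|Y(z)\|_-\le C\Lambda r\sqrt{kL}/\eta .
$$
\end{lemma}

\begin{proof}
The left side is the supremum of $X(w,z)=\Real\langle Y(z),w\rangle$, where $w$ ranges over the image of the unit ball under $(\eta\Sigma)^{-1/2}$. Here $|w|\le1/\eta$ and $|z|\le r$, so
$$
 \E|X(w,z)-X(w',z')|^2\le2\Lambda^2r^2|w-w'|^2+2\Lambda^2\eta^{-2}|z-z'|^2 .
$$
The right side is the mean square increment of $2\Lambda r\Real\langle\omega,w\rangle+2\Lambda\eta^{-1}\Real\langle\omega',z\rangle$, for independent standard Gaussian vectors $\omega,\omega'$. By the Sudakov--Fernique inequality~\cite[Ch.~2]{AT},
$$
 \E\sup X\le\frac{2\Lambda r}\eta\Big(\sqrt{\eta\tr\Sigma^{-1}}+\sqrt{\tr\eta(\eta\,\Id+|J|)^{-1}}\Big).
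$$
The second trace is at most $k+\eta\tr\Sigma^{-1}$. Since $X$ has variance at most $(\Lambda r/\eta)^2$, the Borell--TIS inequality~\cite[Ch.~2]{AT} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Each of the finitely many assertions below fails with probability at most $CQ^{-4}$.

Condition (a) follows from Lemma~\ref{lem:sv}(ii) and the usual tail bounds for norms of Gaussian vectors and matrices. The same lemma gives $s_j\ge\eu^{-2}(k+j)/\sqrt{n+1}$ for all $j$ with $k+j\ge2L$. As $\eta\le s_1$ and $\eta\le k/\sqrt n$,
\begin{equation}\label{eq:trace}
 \eta\tr\Sigma^{-1}\le2L+Ck\sum_{j\le p}\frac1{k+j}\le CkL .
\end{equation}

Now condition on $x$ and $J$. A Gaussian form with covariance $\langle z,z'\rangle^j$ has mean square increments at most $j^2r^{2j-2}|z-z'|^2$ on $\{|z|\le r\}$. So the part of degree at least $j_0\in\{1,2\}$ in~\eqref{eq:jet}, for $\ell\le d$, satisfies the hypothesis of Lemma~\ref{lem:sup} with
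$$
 \Lambda^2=\sum_{j\ge j_0}\frac{j^2}{j!}(dr^2)^{j-1}\le C(dr^2)^{j_0-1}.
$$
With $j_0=2$ we get $\|h(x+z)-Jz\|_-\le Cr^2\sqrt{dkL}/\eta=Cc_1r$. This is (b) if $c_1$ is small. With $j_0=1$ we get
$$
 \|\dot h(x+z)-\dot h(x)\|_-\le Cr\sqrt{kL}/\eta\le Cr\sqrt{nL}/\theta\le W/2 .
$$

It remains to bound $\dot h(x)$. It has $m$ nonzero entries, of variance at most $2/d$, so $|\dot h(x)|^2\le CmL/d$. It is independent of $J$, whose law is invariant under left multiplication by unitary matrices. Hence its coordinates in an eigenbasis of $\Sigma$ have squared modulus at most $(CL/p)|\dot h(x)|^2$. From $p+k=n+1$ we get $1/p\le k/n$. By~\eqref{eq:trace} and~\eqref{eq:m},
$$
 \|\dot h(x)\|_-^2\le\frac{CkL}{\eta^2}\cdot\frac{Lk}n\cdot\frac{mL}d=\frac{CL^3m}{\theta^2d}\le\frac{CL^7k}{\theta^2d}.
$$
Since $W^2=(c_1C_1)^2L^7k/(\theta^2d)$, condition (c) holds if $C_1$ is large.
\end{proof}

\subsection{Bounding the error along one step}

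Put $K=C_2\gamma L^5\sqrt n$, with $C_2$ large.

\begin{proposition}\label{prop:step}
Let $(h_t,\dot h_t,x)$ be regular and $0<\tau\le\theta^2/K$. There is a procedure \alg{Step} which, from $f$, $g$ and $x$ given with error $\delta$, computes a unit representative of $\Phi_{t,t+\tau}(x)$ with error $Q^C\delta$. It performs $\Oh(NL^3)$ operations.
\end{proposition}

We use the chart $z\mapsto x+z$, where $x^\perp$ is identified with $\C^n$ through a Householder matrix. Put $H(s,z)=h_{t+s}(x+z)$ and $A(s,z)=D_zH(s,z)$. The inverse of the Fubini--Study metric at $z$ is proportional to $\Id+zz^*$. So the normal flow is $z'=v(s,z,z)$, where
\begin{gather*}
 v(s,z,w)=-BA_2^*(A_1BA_2^*)^{-1}\partial_sH(s,z),\\
 A_1=A(s,z),\qquad A_2=A(\bar s,w),\qquad B=\Id+zw^* .
\end{gather*}
We allow $s$ to be complex. Then $v$ is holomorphic in $(s,z)$ and antiholomorphic in $w$.

Let $q=2\gamma L$. As $C_2$ is large, the hypothesis on $\tau$ gives
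\begin{equation}\label{eq:tau}
 \tau qW\le10^{-3}r .
\end{equation}

\begin{lemma}\label{lem:field}
If $|s|\le2\tau$ and $\|z\|_+,\|w\|_+\le r/2$, then $\|(A_1BA_2^*)^{-1}\|\le7/\eta^2$ and $\|v(s,z,w)\|_+\le8W$.
\end{lemma}

\begin{proof}
Write $h=h_t$, $\dot h=\dot h_t$, and let $P$ be the coordinate projection onto the block $I$. Then
$$
 H(s,z)=h(x+z)+(\cos s-1)Ph(x+z)+\sin s\;\dot h(x+z).
$$
By~\eqref{eq:norms} and (a), the operator norm of $P$ for $\|\cdot\|_-$ is at most
$$
 (\|J\|/\eta)^{1/2}\le(C_1n\sqrt L/\theta)^{1/2}\le10^{-3}/\tau .
$$
For $\|z\|_+\le r$ we have $\|h(x+z)\|_-\le2r$. So (b), (c) and~\eqref{eq:tau} give
$$
 \|H(s,z)-Jz\|_-\le r/50,\qquad\|\partial_sH(s,z)\|_-\le2W .
$$
By Cauchy's estimate, $A_1-J$ and $A_2-J$ have norm at most $1/25$ as maps from $\|\cdot\|_+$ to $\|\cdot\|_-$.

It follows from~\eqref{eq:norms} that $S_i=J^\dagger(A_iJ^\dagger)^{-1}$ is a right inverse of $A_i$ with $\|S_iy\|_+\le\frac32\|y\|_-$. For $\xi\in\ker J$ put $T_i\xi=\xi-S_iA_i\xi$. Then $\|T_i\xi-\xi\|_+\le0.06|\xi|$, and $T_i$ is an isomorphism from $\ker J$ onto $\ker A_i$. Also $\|B^{-1}-\Id\|\le0.01$. Hence $T_2^*B^{-1}T_1$ is within $0.14$ of the identity of $\ker J$.

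Given $y\in\C^p$, there is therefore a unique $\xi\in\ker J$ such that $\nu=S_1y+T_1\xi$ satisfies $T_2^*B^{-1}\nu=0$. We have $|\xi|\le1.9\|y\|_-$, and so $\|\nu\|_+\le4\|y\|_-$. Now $B^{-1}\nu$ is orthogonal to $\ker A_2$, so $\nu=BA_2^*y'$ for some $y'$, and $A_1BA_2^*y'=A_1\nu=y$. Thus $A_1BA_2^*$ is invertible. Moreover $y'=S_2^*B^{-1}\nu$ has norm at most $7|y|/\eta^2$. Taking $y=-\partial_sH$ gives the bound on $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By Lemma~\ref{lem:field} and Cauchy's estimate, $v$ is $(32W/r)$-Lipschitz in each of $z$ and $w$ on the ball $\{\|\cdot\|_+\le r/4\}$. Consider the operator
$$
 z(\cdot)\longmapsto\int_0^{\,\cdot}v\big(s,z(s),z(\bar s)\big)\,ds
$$
on holomorphic maps from $\{|s|<2\tau\}$ to this ball. The integrand is holomorphic in $s$, and by~\eqref{eq:tau} the operator is a contraction. Its fixed point $z(\cdot)$ agrees with the normal flow for real $s$. Since $\|z'\|_+\le8W$, the function $z'$ differs from its Taylor polynomial of degree less than $q$ by at most $16W2^{-q}$ on $\{|s|\le\tau\}$.

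Let $s_j=\tau\eu^{2\pi ij/q}$ for $j\in\mathbb Z/q\mathbb Z$. Let $\mathcal I$ be the linear map that interpolates values at these nodes by a polynomial of degree less than $q$, integrates it from~0, and evaluates the result at the nodes. The interpolant is $\sum_l\varphi_l(s/\tau)^l$, where each $\varphi_l$ is a discrete Fourier coefficient of the values. So $\mathcal I$ has norm at most $\tau q$ for the maximum norm.

The procedure starts from $z_j=0$, repeats $q$ times the assignment
\begin{equation}\label{eq:picard}
 (z_j)_j:=\mathcal I\big(v(s_j,z_j,z_{-j})\big)_j,
\end{equation}
and returns $(x+z_0)/|x+z_0|$.

By~\eqref{eq:tau}, the map~\eqref{eq:picard} is a $\frac12$-contraction on the ball of radius $r/4$ and sends it into the ball of radius $r/16$. It moves the exact values $z(s_j)$ by at most $(\tau q+\tau)16W2^{-q}\le r2^{-q}$. By (a), we have $r\ge Q^{-C}$, and our two norms are within a factor $Q^C$ of the Euclidean ones. By (F1), (F2) and Lemma~\ref{lem:field}, each application of~\eqref{eq:picard} is computed with error $Q^C\delta\le r/8$. So the computed iterates stay in the ball, and their distance $\Delta$ from the exact values obeys
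$$
 \Delta_{\rm new}\le\Delta/2+r2^{-q}+Q^C\delta .
$$
As $2^{-q}=\e^2\le\delta$ and $s_0=\tau$, the error bound follows. The cost is dominated by $q^2$ evaluations of $v$.
\end{proof}

\subsection{Returning to the variety}

Call a pair $(h,x)$ {\em tame} if $x\in M(h)$, $\|h\|\le Q^2$ and $\sigma(J)\ge Q^{-2}$. A regular triple gives a tame pair, and tameness survives the deletion of equations. Let $\pr(y)$ be the point of $M(h)$ nearest to $y$. Define
$$
 \alg{Ret}(h,y)=y'/|y'|,\qquad y'=y-Dh(y)^\dagger h(y).
$$
A {\em kick} replaces $y$ by $y+\e\omega$, where $\omega$ is a new standard Gaussian vector in $\C^{n+1}$.

\begin{proposition}\label{prop:kick}
Fix $h$ such that $V(h)$ is smooth of codimension $p$.
\begin{enumerate}
\item[(i)] If $(h,x)$ is tame and $|y-x|\le3Q\e$, then $\pr(y)$ is well defined. From data with error $\delta$, the computed value of $\alg{Ret}(h,y)$ is within $Q^C\delta$ of $\pr(y)$.
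\item[(ii)] There is a family of measures $\mathcal P(x,\cdot)$ on $V(h)$, indexed by the tame points $x\in V(h)$, with the following properties. For every measurable $E\subset V(h)$,
$$
 \int_{\rm tame}\mathcal P(x,E)\,d\vol(x)\le(1+1/Q)\vol(E).
$$
If $y$ is within $Q^C\e^2$ of a unit representative of a tame point $x$, then
$$
 \Prob\{\pr(y+\e\omega)\in E,\ |\omega|\le Q\}\le\mathcal P(x,E).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The real manifold $M=M(h)$ is the zero set of $(h,|\cdot|^2-1)$. At a tame point the derivative of this map has least singular value at least $Q^{-C}$, and its second derivatives nearby are at most $Q^C$. By the implicit function theorem, in a ball of radius $Q^{-C}$ around that point, $M$ is the graph over its tangent space of a function with second derivatives at most $Q^C$. In particular $\pr$ is well defined in a concentric ball of radius $Q^{-C}$.

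(i) In this ball $\alg{Ret}(h,\cdot)$ has second derivatives at most $Q^C$. It fixes $M$. Its derivative at $x'\in M$ annihilates the normal space, which is the sum of $(\ker Dh(x'))^\perp$ and $\mathbb Rx'$. Taylor's formula at $x'=\pr(y)$ gives $|\alg{Ret}(h,y)-\pr(y)|\le Q^C\e^2$. Now add the errors from (F1) and (F2).

(ii) Let $\rho=2Q\e$, and let $\phi$ be the density of $\e\omega$, set to zero outside the ball of radius $\rho$. We identify $E$ with its preimage in $M$ and put
$$
 \mathcal P_0(x,E)=\int\phi(w-x)\,\mathbf 1_E(\pr(w))\,dw .
$$
This does not depend on the unit representative $x$. If $|y-x|\le Q^C\e^2$ and $|w-y|\le Q\e$, the density of $y+\e\omega$ at $w$ is at most $(1+Q^C\e)\phi(w-x)$. So the second property holds for $\mathcal P=(1+Q^C\e)\mathcal P_0$.

For the first, write $w=z+\nu$, where $z=\pr(w)$ and $\nu$ is normal to $M$ at $z$, with $|\nu|\le\rho$. The Jacobian of $(z,\nu)\mapsto w$ is at most $(1+Q^C\rho)^{2n+1}\le1+Q^C\e$. Therefore
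$$
 \int_{\rm tame}\mathcal P_0(x,E)\,dx\le(1+Q^C\e)\int_E\Big(\int_{\rm tame}\int_{(T_zM)^\perp}\phi(z+\nu-x)\,d\nu\,dx\Big)dz ,
$$
where $\nu$ is restricted to $|\nu|\le\rho$. For fixed $z$, only points $x$ within $2\rho$ of $z$ contribute. If there is a tame one, then $M$ is there a graph over $T_zM$ with slope at most $Q^C\rho$. So $(x,\nu)\mapsto z+\nu-x$ is injective, with Jacobian at least $1-Q^C\e$. The inner double integral is thus at most $(1+Q^C\e)\int\phi\le1+Q^C\e$. Volumes on $M$ and on $V(h)$ differ by a constant factor, and the claim follows since $\gamma$ is large.
\end{proof}

\subsection{Certifying the output}

Let $\hat f$ be the system held by the algorithm. The procedure \alg{Test}$(\hat f,x)$ computes an approximate inverse $X$ of $J=J(\hat f,x/|x|)$. It accepts if, in floating-point arithmetic,
$$
 \big||x|-1\big|\le\e,\quad\|\hat f\|\le2Q^2,\quad|\hat f(x)|\le\e,\quad\|X\|_F\le Q^3,\quad\|\Id-XJ\|_F\le\tfrac12 .
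$$

\begin{lemma}\label{lem:test}
If \alg{Test} accepts, then $x$ is an approximate zero of every $f$ with $\|f-\hat f\|\le\e$.
\end{lemma}

\begin{proof}
Normalize $x$. Allowing for the errors in (F1) and in the matrix product, we have $\|f\|\le4Q^2$, $|f(x)|\le Q^C\e$ and $\sigma(J(f,x))\ge Q^{-4}$. The second derivatives of $f$ near $x$ are at most $Q^C$. The Newton--Kantorovich theorem in $x+x^\perp$ yields a zero $\zeta$ with $d_\PP(x,\zeta)\le Q^C\e$ and $\mu\le Q^C$. Theorem~\ref{thm:gamma} applies since $\gamma$ is large.
\end{proof}

\section{Analysis of the Homotopy}\label{sec:hom}

We can now describe \alg{BH}. It uses $\hat f$ wherever $f$ appears, and draws Gaussians as in (F3). Each $\omega$ is a new standard Gaussian vector.

\begin{center}
\begin{minipage}{0.92\textwidth}
\begin{tabbing}
nn\=nn\=nn\=nn\=\kill
Algorithm \alg{BH}\\
\>$x:=\omega/|\omega|$\\
\>{\tt for} each block $I=\{p_0+1,\dots,p_1\}$, in increasing order\\
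\>\>draw a standard system $G=(G_i)_{p_0<i\le p}$ with the degrees of \S\ref{ss:blocks}\\
\>\>$g:=\alg{Insert}(f_{\le p_0},x,G)$, and define $h_t$ by~\eqref{eq:ht}\\
\>\>\alg{Traverse}$(0,\pi/2)$\\
\>\>$x:=\alg{Ret}(f_{\le p_1},x+\e\omega)$\\
\>{\tt if} \alg{Test}$(\hat f,x)$ accepts {\tt return} $x$ {\tt else fail}\\[6pt]
Procedure \alg{Traverse}$(t,\tau)$\\
\>{\tt if} $I$ is wide, $\tilde\theta:=\eu^{-2}$; {\tt else} compute $\tilde\theta\in[\theta/2,\theta]$, where $\theta=\theta(h_t,x)$\\
\>{\tt if} $\tau>\tilde\theta^2/K$\\
\>\>\alg{Traverse}$(t,\tau/2)$; \alg{Traverse}$(t+\tau/2,\tau/2)$\\
\>{\tt else}\\
\>\>$y:=\alg{Step}(t,\tau,x)$\\
\>\>{\tt if} $I$ is wide, $y:=y+\e\omega$\\
\>\>$x:=\alg{Ret}(h_{t+\tau},y)$
\end{tabbing}
\end{minipage}
\end{center}

Times are stored exactly, as dyadic multiples of $\pi/2$. A wide block is traversed in $\Oh(K)$ equal steps, at times fixed in advance. The kick that closes each block prevents errors from being amplified from one block to the next.

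\begin{theorem}\label{thm:main}
Algorithm \alg{BH} uses $\Oh(NL)$ random bits. Let $f$ be standard and independent of these bits, and let $\hat f$ be a function of $f$ with $\|\hat f-f\|\le\e^2$. For every $R\ge1$, with probability at least $1-1/Q-\Oh(R^{-3/2})$, the algorithm returns a point after at most $R\sqrt n\,NL^9$ operations.
\end{theorem}

\subsection{Bounding errors in the homotopy}

We accompany the computed point $x$ by an exact point $\xi\in\PP^n$, its {\em shadow}. The shadow is defined from the true system $f$ and from the exact Gaussians of (F3).

Initially $\xi$ is the class of the first vector $\omega$. In each block, $g$ denotes the exact output of \alg{Insert} on $(f_{\le p_0},\xi,G)$, and $h_t$ the exact homotopy. A call to \alg{Step} replaces $\xi$ by $\Phi_{t,t+\tau}(\xi)$. A kick applied to a computed vector $y$ replaces $\xi$ by the class of $\pr(y+\e\omega)$, taken for the system to which \alg{Ret} is applied next. Thus the shadow absorbs the rounding errors at each kick.

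We examine the shadow at certain {\em checkpoints}. In a wide block these are the start of \alg{Traverse} and the moments just before and just after each of its kicks. In a narrow block the shadow follows a path $\xi_t$ that does not depend on the step lengths. Its checkpoints are the multiples of $\tau_*$ in $[0,\pi/2]$, where $\tau_*$ is the largest number $2^{-i}\pi/2$ not exceeding $1/(4KQ^2)$. All of them are examined at the start of \alg{Traverse}.

We {\em abandon} the shadow as soon as one of the following events occurs.
\begin{enumerate}
\item[(E1)] $\|f\|>Q$, or a variable $U$ of (F3) is drawn outside $[Q^{-3},1-Q^{-3}]$.
\item[(E2)] The exact matrix $Z$ in \alg{Insert} has $\sigma(Z)<Q^{-2}$.
\item[(E3)] The triple $(h_t,\dot h_t,\xi)$ is not regular at a checkpoint.
\end{enumerate}

\begin{proposition}\label{prop:shadow}
\begin{enumerate}
\item[(i)] Until the shadow is abandoned, $x$ and the outputs of \alg{Step} are within $Q^C\e^2$ of a unit representative of the corresponding $\xi$.
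\item[(ii)] At each checkpoint, the law of $(f,g,\xi)$, restricted to the event that the shadow has not been abandoned before, is at most $2\Pi_t$. Likewise, before each block the restricted law of $(f_{\le p_0},\xi)$ is at most $2\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Outside (E1), all Gaussian vectors and systems drawn have norm at most $Q$. We define three error bounds of the form $Q^C\e^2$.
\begin{itemize}
\item $\delta_0$ bounds the error in the initial point. It also bounds the error in Proposition~\ref{prop:kick}(i) when the system is part of $f$, and is therefore known with error $\e^2$.
\item $\delta_1\ge\delta_0$ bounds the error in \alg{Insert} when $x$ has error $\delta_0$.
\item $\delta_2\ge\delta_1$ bounds the error in Proposition~\ref{prop:kick}(i) for the system $h_t$, when $g$ has error $\delta_1$.
\end{itemize}
In the last two lines of \alg{Traverse} and in the closing kick, the argument $y$ of \alg{Ret} is a stored vector. It differs from the vector defining the shadow only by the error in forming $y+\e\omega$, which is $Q^C\e^2$ and is included in these bounds.

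We claim that each block starts with error at most $\delta_0$, and that the error in $x$ stays below $\delta_2$ during the block. Suppose that this holds before a step from $t$ to $t+\tau$. In a narrow block, $\theta\ge1/Q$ at all checkpoints, so (F2) provides $\tilde\theta\in[\theta/2,\theta]$ for $\theta=\theta(h_t,\xi)$. No interval of length $\tau_*$ is then bisected. So in both kinds of block the step starts and ends at a checkpoint, and $\tau\le\theta^2/K$.

By Proposition~\ref{prop:step}, the output of \alg{Step} has error $Q^C\delta_2\le\e$. With or without a kick, \alg{Ret} is thus applied within $3Q\e$ of a tame point. By Proposition~\ref{prop:kick}(i), the new $x$ is within $\delta_2$ of the nearest point of $M(h_{t+\tau})$. In a wide block that point represents the new shadow by definition. In a narrow block it does so because $M(h_{t+\tau})$ is locally the circle of representatives of $\xi_{t+\tau}$.

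The closing call to \alg{Ret} involves only $f_{\le p_1}$, and not $g$. So it brings the error back to $\delta_0$. This proves the claim.

(ii) Between blocks, take as reference law that of a standard $f$ with $\xi$ uniform on $V(f_{\le p_0})$. Within a block, take $\Pi_t$. We show that after $j$ kicks the restricted law is at most $(1+1/Q)^j$ times the reference law.

This holds at the start. It is preserved by insertion (Lemma~\ref{lem:insert}), by the flow (Proposition~\ref{prop:flow}), and by discarding $g$ at time $\pi/2$ (Proposition~\ref{prop:Pi}(ii)). Abandoning the shadow only decreases the measure.

At a kick, condition on $f$ and on everything drawn so far. Then $y$ and $\xi$ are fixed and $\omega$ is independent of them. By (i) and Proposition~\ref{prop:kick}(ii), the restricted law of the new shadow is at most $\mathcal P(\xi,\cdot)$, which depends only on $\xi$ and the current system. Integrating against the bound for the old law costs a factor $1+1/Q$. There are $\Oh(KL)\le Q/2$ kicks in all, so the total factor is at most~2.
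\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

{\em Random bits.} The polynomials $G_i$ of degree at least~2 have $N$ coefficients in all. The linear forms, the initial point and the closing kicks need $\Oh(n^3)$ Gaussians. Wide blocks exist only if $n\ge L^4$, and their kicks then need $\Oh(nKL)=\Oh(n^{3/2}L^6)=\Oh(n^3)$ Gaussians. By~\eqref{eq:N} the total is $\Oh(N)$, and each Gaussian takes $\Oh(L)$ bits.
\smallskip

{\em Probability of abandonment.} Event (E1) has probability $\Oh(NQ^{-3})$. By Lemma~\ref{lem:insert} and Proposition~\ref{prop:shadow}(ii), the shadow is abandoned through (E2) with probability $\Oh(nLQ^{-2})$. There are $\Oh(KLQ^2)$ checkpoints. By Propositions~\ref{prop:reg} and~\ref{prop:shadow}(ii), it is abandoned through (E3) with probability $\Oh(KLQ^{-2})$. The sum is at most $1/Q$ because $C_0$ is large.

If the shadow is never abandoned, the final $x$ is within $\delta_0$ of a zero of $f$, and within $4Q\e$ of a tame one. Then $|\hat f(x)|\le Q^C\e^2$ and $\sigma(J(\hat f,x/|x|))\ge Q^{-2}/2$, so \alg{Test} accepts.
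\smallskip

{\em Number of steps.} Consider a narrow block, and put $\theta_t=\theta(h_t,\xi_t)$. The number of steps is one more than the number of bisections. An interval $[t,t+\tau]$ is bisected only if $\theta_t^2<4K\tau$. By Lemma~\ref{lem:sv}(ii) and Proposition~\ref{prop:shadow}(ii), this happens, with the shadow not abandoned, with probability at most $\min\{1,C(K\tau)^2\}$.

There are $\pi/(2\tau)$ dyadic intervals of length $\tau$. By Minkowski's inequality, the number of bisections, counted as zero if the shadow is abandoned, has $L^{3/2}$ norm at most
$$
 \sum_{\tau=2^{-i}\pi/2}\frac\pi{2\tau}\min\{1,C(K\tau)^{4/3}\}\le CK .
$$
Indeed, the terms with $K\tau\ge1$ and those with $K\tau<1$ each form a geometric series with largest term at most $CK$.

Wide blocks take $\Oh(K)$ steps, and there are at most $L$ blocks. So the total number of steps has $L^{3/2}$ norm $\Oh(KL)=\Oh(\sqrt n\,L^6)$. Each step, bisection or insertion costs $\Oh(NL^3)$ operations. Markov's inequality concludes the proof.\qed

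\section{Proof of Theorem B}\label{sec:B}

We first replace the random bits by digits of the input, following the idea of~\cite{La17}. Put $\mathcal T_L=\sqrt n\,NL^9$.

\begin{proposition}\label{prop:run}
There are a constant $\gamma'$ and a deterministic procedure \alg{Run}$(L,R)$, for $L\ge C_0\log N$ and $R\ge1$, which works with any round-off unit $u\le Q^{-\gamma'}$. It performs $\Oh(R\,\mathcal T_L)$ operations, and it either fails or returns an approximate zero of $f$. For Gaussian $f$ it fails with probability $\Oh(1/Q+R^{-3/2})$.
\end{proposition}

\begin{proof}
Let $X_1,\dots,X_{2N}$ be the real and imaginary parts of the coefficients of the input. They are independent standard real Gaussians. Let $\beta=(2\gamma+1)L$. Choose $\beta'=\Oh(L)$ so that $2N\beta'$ bits suffice for \alg{BH}, and choose $\gamma'$ so that $Q^{-\gamma'}\le2^{-\beta-\beta'}Q^{-4}$.

The procedure reads the input and replaces each $X_i$ by $2^{-\beta}\lfloor2^\beta X_i\rfloor$. After the scaling of \S2.1, whose rounding error is covered by (F1), this gives $\hat f$. The next $\beta'$ binary digits of all the $X_i$ form a string $\mathbf b$. The procedure runs \alg{BH} on $\hat f$ with the bits $\mathbf b$, and fails if more than $R\,\mathcal T_L$ operations are needed.

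If a point is returned, \alg{Test} has checked that $\|\hat f\|\le3Q^2$. Then $\|f-\hat f\|\le\e$, and the point is an approximate zero of $f$ by Lemma~\ref{lem:test}. This holds for every input.

Except with probability $\Oh(1/Q)$, all coefficients have modulus at most $Q$. Then each $X_i$ is read with error at most $uQ$. Its digits are read correctly unless it lies within $uQ$ of a multiple of $2^{-\beta-\beta'}$, which has probability $\Oh(Q^{-3})$. So, at the price of $\Oh(1/Q)$ in probability, we may suppose that $\hat f$ and $\mathbf b$ are formed from the true digits. In that case $\|\hat f-f\|\le\e^2$.

On an interval of length $2^{-\beta}$ meeting $[-Q,Q]$, the Gaussian density varies by a factor $1+\Oh(Q2^{-\beta})$. Hence the law of $(\hat f,\mathbf b)$ is within total variation distance $\Oh(NQ2^{-\beta}+1/Q)=\Oh(1/Q)$ of the law of $(\hat f,\mathbf b')$, where $\mathbf b'$ is uniform and independent of $f$. The run of \alg{BH}, including its cost and the outcome of \alg{Test}, is a function of this pair. Theorem~\ref{thm:main} now gives the bound on the probability of failure.
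\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $L_j=\lceil C_0\log N\rceil+2j$. For $j=0,1,2,\dots$, algorithm \alg{BHVar} sets $u=2^{-\gamma'L_j}$ and calls \alg{Run}$(L_j,2^j)$, until a point is returned. That point is an approximate zero of $f$.

Round $j\ge1$ is reached only if round $j-1$ fails. By Proposition~\ref{prop:run} this has probability $\Oh(2^{-3j/2})$; no independence between rounds is needed. So the algorithm stops almost surely, and
\begin{align*}
 \E\,\mathsf{cost}(f)&=\Oh\Big(\sum_{j\ge0}2^{-3j/2}\,2^j\sqrt n\,NL_j^9\Big)=\Oh(\sqrt n\,N\log^9N),\\
 \E\,|\log u_*(f)|&=\Oh\Big(\sum_{j\ge0}2^{-3j/2}L_j\Big)=\Oh(\log N).
\end{align*}
For the bit cost, multiply the $j$th term of the first sum by $L_j^{\Oh(1)}$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

Given $u$, let $L=\lfloor|\log u|/\gamma'\rfloor$. If $c$ is small enough, the hypothesis $u\le N^{-1/c}$ implies $L\ge C_0\log N$. Algorithm \alg{BHFix} is the single call \alg{Run}$(L,Q^{2/3})$.

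By Proposition~\ref{prop:run}, any point it returns is an approximate zero of $f$. It fails with probability $\Oh(1/Q)=\Oh(u^{1/\gamma'})$, which is at most $u^c$ when $c$ is small and $u\le N^{-1/c}$.

For $1\le R\le Q^{2/3}$, the computation of \alg{Run}$(L,R)$ is an initial part of that of \alg{BHFix}. So \alg{BHFix} spends more than $R\,\mathcal T_L$ operations in \alg{BH} with probability $\Oh(1/Q+R^{-3/2})$. Its average number of operations is therefore
\begin{equation}\tag*{\qed}
 \Oh\Big(\mathcal T_L\Big(1+\int_1^{Q^{2/3}}\big(Q^{-1}+R^{-3/2}\big)\,dR\Big)\Big)=\Oh(\sqrt n\,N\,|\log u|^9).
\end{equation}

\end{document}
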